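\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ddbar}{\overline\partial}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title[Morse inequalities with optimal remainder]{Morse inequalities with optimal remainder on CR manifolds with $S^1$-action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the weak and strong Morse inequalities of Hsiao and Li, for the $m$-th Fourier component of the Kohn--Rossi cohomology of a compact $(2n-1)$-dimensional CR manifold with a transversal CR $S^1$-action, hold with remainder $O(m^{n-2})$ in place of $o(m^{n-1})$. Nothing is assumed about the Levi form, and the order is optimal in every dimension and degree. In particular, Demailly's holomorphic Morse inequalities on a compact complex manifold of dimension $d$ hold with remainder $O(m^{d-1})$. This contains the corank one case of a conjecture of Ma, Marinescu and Zelditch.
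\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Morse inequalities are one of the few tools that produce CR functions, or control Kohn--Rossi cohomology, when the Levi form degenerates or changes signature. Their model is Demailly's theorem \cite{D85} on the powers $L^m$ of a Hermitian holomorphic line bundle; see \cite{MM} for a full account. Let $X$ be a compact CR manifold of dimension $2n-1$ with a transversal CR $S^1$-action. Hsiao and Li \cite[Theorems 2.2 and 2.5]{HL} bounded the dimensions of the Fourier components $H^q_{b,m}(X)$, and their alternating sums, by $m^{n-1}$ times integrals of the Levi determinant, up to an error $o(m^{n-1})$. Huang and Shao \cite{HS} added coefficient bundles and coverings, and Puchol \cite{Pu} treated complex orbifolds. In all these results the error comes without a rate.

Rates are known under extra hypotheses. For semipositive $L$ on a manifold of complex dimension $d$, Berndtsson \cite{Be} proved $\dim H^q(L^m)=O(m^{d-q})$, and Wang and Zhou \cite{WZ} proved the analogue for weakly pseudoconvex $X$. Nef and pseudoeffective bundles on K\"ahler manifolds were recently treated by Qin \cite{Q} and by Chen, Shao, Wang and Zhou \cite{CSWZ}. For $q=0$ on projective varieties there are effective algebraic bounds \cite{YZ}. When the curvature has rank at most $r$ everywhere, Ma, Marinescu and Zelditch \cite{MMZ} conjectured a bound equivalent to $\dim H^q(L^m)=O(m^r)$ (see \cite[\S1]{Q}). Bouche \cite{Bou} had obtained this under a foliation hypothesis. Qin \cite[Theorem A]{Q} proved it for $q=0,d$, and obtained $O(m^{r+\varepsilon})$ in the other degrees.

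None of these results covers a Levi form of arbitrary, varying signature in all degrees. The Riemann--Roch formula shows what the best possible error would be.

\begin{question}\label{question}
Do the Morse inequalities hold with remainder $O(m^{n-2})$ on every such $X$?
\end{question}

We show that they do; see Theorems~\ref{weak} and~\ref{strong}. The proof starts from the fact that the cohomology does not depend on a certain weight, whereas the Morse integral does. If some other weight gives a smaller integral, the known inequality for that weight already yields ours. So we may assume that the integral is minimal. The Euler--Lagrange equation then says that the relevant eigenvalue of the Levi form cannot change sign along its own eigendirection. This allows us to build a Hermitian metric, depending on $m$, in which the two signs are separated by a region of bounded geometry and volume $O(m^{n-2})$. Up to an error of that order, the alternating count of small eigenvalues is then an index localized on the positive side.

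Several ingredients are borrowed. Minimizing Morse integrals over all weights was proposed by Demailly \cite{D10}. The propagation argument in Lemma~\ref{EL} is of the type used by Bony \cite{Bo}. The first scaling is modelled on the decomposition of Fefferman and Phong \cite{FP}, and the second uses the exponential coordinates of Nagel, Stein and Wainger \cite{NSW}. The estimate \eqref{bochner} is the one behind the weak $Z(q)$ condition \cite{HR}.

\subsection{Set up and terminology}

We use the conventions of \cite{HL}. Thus $(X,T^{1,0}X)$ is a smooth compact connected CR manifold of dimension $2n-1$, $n\ge2$. The circle acts by CR automorphisms, freely at some point, and its generator $T$ satisfies $\mathbb CTX=\mathbb CT\oplus T^{1,0}X\oplus T^{0,1}X$. We put
\[d=n-1.\]
Let $E$ be a rigid CR vector bundle, by which we mean the pull-back of a holomorphic orbifold vector bundle on $X/S^1$. The $E$-valued $(0,q)$-forms with $Tu=imu$ form a $\ddbar_b$-complex. Its cohomology is $H^q_{b,m}(X,E)$, and we write $h^q_m$ for the dimension.

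Fix an invariant Hermitian metric in which the above splitting is orthogonal and $|T|=1$. Let $X(q)$ be the set where the Levi form $\mathcal L_x$ is nondegenerate with exactly $q$ negative eigenvalues, and set
\[
\mathcal I_q=\frac1{2\pi^n}\int_{X(q)}|\det\mathcal L_x|\,dv_X,\qquad
\mathcal M_q=\sum_{j=0}^q(-1)^{q-j}\mathcal I_j .
\]
The constants in $O(\cdot)$, $\lesssim$ and $\approx$, and all quantities called fixed, are independent of $m$ and of the point considered.

\subsection{Transversal Hermitian geometry}

The quotient $M=X/S^1$ is a compact effective complex orbifold of dimension $d$. It is uniformized by slices transversal to $T$, on which the finite isotropy groups act. We fix finitely many slices, relatively compact parts of which cover $M$. Local computations are always done in these slices.

In the coordinates $(z,\theta)$ of \cite{BRT}, $T=\partial_\theta$ and $T^{1,0}X$ is spanned by $\partial_{z_j}+i\varphi_{z_j}\partial_\theta$ with $\varphi=\varphi(z)$ real. The substitution $u=e^{im\theta-m\varphi}\tilde u(z)$ turns $\ddbar_b$ into $\ddbar$ \cite[Lemma 2.11]{HL}. Hence
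\[H^q_{b,m}(X,E)=H^q(M,L^m\otimes E),\]
where $L$ is the orbifold line bundle associated with $X\to M$. It carries the metric $h=e^{-2\varphi}$, with curvature $R=2\mathcal L$. We regard $R$ as a closed $(1,1)$-form, as a Hermitian form and, given a metric on $M$, as an endomorphism. If its eigenvalues are $\lambda_1\le\dots\le\lambda_d$, then for $q<d$
\begin{equation}\label{Mq}
\mathcal M_q=\mathcal M_q(h):=\frac{(-1)^q}{d!}\int_{\{\lambda_{q+1}>0\}}c_1(L,h)^d .
\end{equation}

Any other smooth metric $h'=he^{-2\psi}$ on $L$ arises in the same way from the CR structure $\{Z+i(Z\psi)T: Z\in T^{1,0}X\}$. So the strong Morse inequalities of \cite[Theorem 2.5]{HL}, with coefficients as in \cite[Theorem 1.1]{HS}, give
\begin{equation}\label{old}
\sum_{j=0}^q(-1)^{q-j}h^j_m\le \rk E\cdot\mathcal M_q(h')\,m^d+o(m^d)\qquad\text{for every }h'.
\end{equation}

\begin{definition}
We call $h$ \emph{$q$-minimal} if $\mathcal M_q(h)\le\mathcal M_q(h')$ for all smooth metrics $h'$ on $L$.
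\end{definition}

We fix a Hermitian metric on $E$, and a Hermitian metric $\omega$ on $M$ with Chern connection $\nabla$.

\subsection{Scaled coordinates}\label{scaled}

A Hermitian metric $g$ on $M$, depending on $m$, has \emph{bounded geometry} if every point lifts to the centre of a smooth chart of fixed radius, inside a slice, in which $g$, $g^{-1}$ and the complex structure $J$ have derivatives $O(1)$ of every order $\ge0$. A function, tensor or connection is \emph{$g$-bounded} if the same holds for its coefficients in these charts.

For small fixed $r$, a maximal $r/2$-separated subset of $M$ gives balls $B_\alpha=B(x_\alpha,r)$ in the slices whose images cover $M$ with bounded overlap. It also gives $g$-bounded functions $\rho_\alpha\in C_c^\infty(B_\alpha)$ such that the $\rho_\alpha^2$, summed over the isotropy groups, form a partition of unity on $M$. Thus $\int_Mf\,dV=\sum_\alpha\int_{B_\alpha}\rho_\alpha^2f\,dV$.

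This construction needs only a chart of fixed radius at each point, with transition maps bounded in every $C^l$. Given such charts, suppose that a positive function or a Hermitian metric is comparable on each chart to its value at the centre. Averaging these values with the partition of unity gives a comparable smooth one, whose derivatives in the charts are bounded by its size. We call this \emph{smoothing}.

\begin{lemma}[cf.\ \cite{NSW}]\label{frame}
Let $e_1,\dots,e_{2d}$ be a real frame with $[e_i,e_j]=\sum c_{ij}^le_l$. Suppose that $\Psi(y)=\exp(\sum y_ie_i)x$ is injective on a ball of fixed radius, and that the $c^l_{ij}$ and all their iterated derivatives along the frame are $O(1)$ on its image. Then on a smaller fixed ball $\Psi$ is a chart in which the frame and its dual have all derivatives $O(1)$.
\end{lemma}

\begin{proof}
Let $A(y)$ be the matrix of $d\Psi(y)$ in the frame. Then $B(\tau)=\tau A(\tau y)$ solves $B'=I-c_y(\Psi(\tau y))B$ with $B(0)=0$, where $(c_y)^l_j=\sum_iy_ic_{ij}^l$. Hence $A=I+O(|y|)$. A $C^l$ bound for $A$ gives a $C^{l+1}$ bound for $c\circ\Psi$, and the equation then gives a $C^{l+1}$ bound for $A$.
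\end{proof}

\subsection{Integral estimates}

Volumes will be estimated with two elementary facts. The first follows from Vitali's covering lemma, the second from integrating in $y_1$ first.

\begin{itemize}
\item[(V1)] Consider a finite measure which is doubling at scales below a fixed $r$. Let $f\ge0$, and suppose that every point where $f$ exceeds a fixed constant is the centre of a ball of radius at most $r$ on which $f$ has mean $O(1)$. Then $\int f\lesssim\int1$.
\item[(V2)] Let $\eta$ be a real $C^1$ function with $|\partial\eta/\partial y_1|\gtrsim a$ on a Euclidean ball of radius $\approx a$. Then $(a^2/|\eta|)^\gamma$, for fixed $0<\gamma<1$, and $a^2\varepsilon/(|\eta|+\varepsilon)^2$ have mean $O(1)$ on the ball, uniformly in $\varepsilon>0$.
\end{itemize}

We also need the following lemma, which is proved in the appendix.

\begin{lemma}\label{integrable}
Let $W$ be a smooth section of a Euclidean vector bundle over $M$ with a metric connection. Where $W\neq0$, let $(\nabla W)^\perp$ be the component of $\nabla W$ orthogonal to $W$. Put
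\[a=|\nabla W|+|W|^{1/2},\qquad b=|(\nabla W)^\perp|+|W|^{1/2}.\]
Then $a^{4/3}b^{2/3}/|W|$ is integrable on $\{W\ne0\}$.
\end{lemma}

\section{Morse inequalities with optimal remainder}

For a Hermitian metric $g$ on $M$, let $D=\ddbar+\ddbar^*$ act on $\Omega^{0,\bullet}(M,L^m\otimes E)$. Then $D^2$ is the $m$-th Fourier component of the Kohn Laplacian for the corresponding invariant metric on $X$. Let $P$ be the spectral projection of $D^2$ for $[0,1]$, and $P_j$ its part in degree $j$. The technical core of the paper is the following asymptotic formula.

\begin{theorem}\label{tech}
Let $0\le q<d$ and suppose that $h$ is $q$-minimal. For all large $m$ there is a Hermitian metric $g=g_m$ on $M$ for which
\[
\sum_{j=0}^q(-1)^{q-j}\Tr P_j=\rk E\cdot\mathcal M_q\,m^d+O(m^{d-1}).
\]
\end{theorem}

\subsection{Main results}

Let $X$ and $E$ be as in Section 1.1. No condition is imposed on the Levi form.

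\begin{theorem}[weak Morse inequalities]\label{weak}
There is a constant $C$ such that, for $0\le q\le n-1$ and $m\ge1$,
\[
\dim H^q_{b,m}(X,E)\le\rk E\,\frac{m^{n-1}}{2\pi^n}\int_{X(q)}|\det\mathcal L_x|\,dv_X+Cm^{n-2}.
\]
\end{theorem}

\begin{theorem}[strong Morse inequalities]\label{strong}
There is a constant $C$ such that, for $0\le q\le n-1$ and $m\ge1$,
\[
\sum_{j=0}^q(-1)^{q-j}\dim H^j_{b,m}(X,E)\le\rk E\,\frac{m^{n-1}}{2\pi^n}\sum_{j=0}^q(-1)^{q-j}\int_{X(j)}|\det\mathcal L_x|\,dv_X+Cm^{n-2}.
\]
For $q=n-1$ the two sides differ by $O(m^{n-2})$.
\end{theorem}

Taking for $X$ the unit circle bundle of $L^*$, we obtain the sharp form of Demailly's theorem.

\begin{corollary}\label{demailly}
Let $(L,h)$ be a Hermitian holomorphic line bundle and $E$ a holomorphic vector bundle on a compact complex manifold $M$ of dimension $d$. Let $M(q)$ be the set where the curvature of $h$ is nondegenerate of index $q$. Then
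\[
\dim H^q(M,L^m\otimes E)\le\rk E\,\frac{m^d}{d!}\int_{M(q)}(-1)^qc_1(L,h)^d+O(m^{d-1}),
\]
and the strong holomorphic Morse inequalities hold with the same remainder.
\end{corollary}

In particular $\dim H^q(M,L^m\otimes E)=O(m^{d-1})$ whenever $M(q)$ is empty. If the curvature has rank at most $d-1$ everywhere, this holds for all $q$, which is the case $r=d-1$ of the conjecture in \cite{MMZ}.

\begin{corollary}
We have $h^0_m\ge\rk E\,(\mathcal I_0-\mathcal I_1)m^{n-1}-Cm^{n-2}$. If $X(q-1)=X(q+1)=\emptyset$, then $h^q_m=\rk E\cdot\mathcal I_q\,m^{n-1}+O(m^{n-2})$.
\end{corollary}

\begin{proof}
The first claim is Theorem~\ref{strong} for $q=1$. For the second, add the strong inequalities of levels $q+1$ and $q-2$ to get the lower bound, and use Theorem~\ref{weak} for the upper bound. Here negative levels are trivial, and level $n$ is the last assertion of Theorem~\ref{strong}.
\end{proof}

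\begin{proposition}[optimality]
For every $n\ge2$ and $0\le q\le n-1$, the term $Cm^{n-2}$ in Theorems~\ref{weak} and~\ref{strong} cannot be replaced by $o(m^{n-2})$.
\end{proposition}

\begin{proof}
Let $M$ be the product of a curve $C_*$ and $d-1$ elliptic curves. Let $L$ be an exterior product of line bundles of degree $\pm1$ with nowhere vanishing curvature, and let $E$ be trivial. If $q<d$, take $C_*=\mathbb P^1$ with degree $1$, and degree $-1$ on exactly $q$ elliptic factors. If $q=d$, take $C_*$ of genus two and all degrees $-1$. On the circle bundle of $L^*$ we have $\mathcal I_j=\delta_{jq}$, while the K\"unneth formula gives $h^j_m=\delta_{jq}(m^d+m^{d-1})$.
\end{proof}

\begin{remark}
Because \eqref{old} enters the proof, the constant $C$ is not effective, and we do not claim that it is locally uniform in the CR structure. We also do not address the conjecture of \cite{MMZ} for $r\le d-2$.
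\end{remark}

\subsubsection{Negative Fourier components}
Reversing the action changes the signs of $m$ and $\mathcal L$. So Theorems~\ref{weak} and~\ref{strong} hold for $m\le-1$, with $|m|$ and $X(n-1-j)$ in place of $m$ and $X(j)$ on the right-hand sides.

\subsection{Minimizers of the Morse integral}

\begin{lemma}\label{EL}
Let $h$ be $q$-minimal, $q<d$. Let $\lambda=\lambda_{q+1}$ be computed with any Hermitian metric on $M$. Let $\Omega$ be an open set on which $\lambda$ is simple, the eigenvalues below it are negative and those above it are positive. Let $S\subset T\Omega$ be the real $2$-plane field underlying its eigenline. Then there is a relatively closed set $F\subset\Omega$ with
\[\Omega\cap\{\lambda>0\}\subset F\subset\{\lambda\ge0\}\]
which is invariant under the local flow of every smooth local section of $S$.
\end{lemma}

\begin{proof}
On $\Omega$ the function $(-1)^q\det R$ is a positive multiple of $\lambda$, and the integrand of \eqref{Mq} is, up to a constant, its positive part. This remains true after replacing $R$ by $R+\varepsilon\partial\ddbar\psi$, with $\psi\in C_c^\infty(\Omega)$ real and $\varepsilon$ small. Define $\mathcal P\psi\,dV=(-1)^qi\partial\ddbar\psi\wedge(iR)^{d-1}$. Differentiating at $\varepsilon=0^+$ gives
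\[
\int_{\{\lambda>0\}}\mathcal P\psi\,dV+\int_{\{\lambda=0\}}(\mathcal P\psi)_+\,dV\ge0 .
\]
Apply the Hahn--Banach theorem on $L^1(\Omega)$ to the sublinear functional $f\mapsto\int_{\lambda>0}f+\int_{\lambda=0}f_+$ and to the zero functional on the range of $\mathcal P$. We obtain a measurable $\vartheta$ with
\[
1_{\{\lambda>0\}}\le\vartheta\le1_{\{\lambda\ge0\}},\qquad\int\vartheta\,\mathcal P\psi\,dV=0\quad\text{for all }\psi .
\]
By averaging over the isotropy group and by approximation, the identity holds for all $C^2_c$ test functions in a slice over $\Omega$.

Since $R$ is closed, $\mathcal P\psi=\Div(A\,d\psi)$, where the real symmetric tensor $A$ is a positive multiple of $(-1)^q$ times the adjugate of $R$. Thus $A=A_0+\lambda A_1$, with $A_0$ a positive definite section of $\operatorname{Sym}^2S$ and $A_1$ smooth. Almost everywhere $\vartheta\lambda=\lambda_+$ and $\vartheta\,d\lambda=d\lambda_+$, because $d\lambda=0$ almost everywhere on $\{\lambda=0\}$. Hence $\vartheta\Div(\lambda A_1d\psi)=\Div(\lambda_+A_1d\psi)$ has integral zero, and
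\begin{equation}\label{weakeq}
\int\vartheta\,\Div(A_0\,d\psi)\,dV=0 .
\end{equation}

Let $F$ be the essential support of $\vartheta$. Take a flow box in which a given section of $S$ is $\partial/\partial y_1$, containing the segment $[0,\tau]\times\{0\}$, and suppose that $0\notin F$. For small $\delta$ put $f=\delta(\tau+\delta-y_1)-|y'|^2$ and $\psi=\zeta(y_1)f_+^l$, where $\zeta=0$ for $y_1\le-\delta$ and $\zeta=1$ for $y_1\ge0$. Then $\vartheta=0$ on $\operatorname{supp}\psi\cap\{y_1\le0\}$. On $\{y_1\ge0,\ f>0\}$ we have $A_0(df,df)\ge c\,\delta^2$ with $c>0$. So for large $l$
\[
\Div(A_0\,d\psi)=lf^{l-2}\big((l-1)A_0(df,df)+f\Div(A_0\,df)\big)>0
\]
there. By \eqref{weakeq}, $\vartheta=0$ almost everywhere near the segment. Thus the complement of $F$ is invariant under all such flows, forwards and backwards, and so is $F$.
\end{proof}

\subsection{The first scaling}

We first deal with the points where two or more eigenvalues are small. Minimality is not used in this step.

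\begin{proposition}\label{first}
For large $m$ there are a Hermitian metric $g_0$ of bounded geometry, a smooth function $K_0\ge1$ and fixed constants $c_0,C_0>0$ such that:
\begin{itemize}
\item[(a)] $d\log K_0$, $mR/K_0$, the connection $\nabla$ and all fixed smooth functions on the slices are $g_0$-bounded;
\item[(b)] where $K_0>C_0$, at most one $g_0$-eigenvalue of $mR/K_0$ has modulus less than $2c_0$;
\item[(c)] $\int_MK_0^{d-1}dV_{g_0}\lesssim m^{d-1}$.
\end{itemize}
\end{proposition}

\begin{proof}
For $d=1$ take $g_0=\omega$ and $K_0=m$. Let $d\ge2$ and write $p=d-1$.

\emph{Step 1: the parameters.} Let $\mu_1\ge\dots\ge\mu_d$ be the moduli of the $\omega$-eigenvalues of $R$. At a given point we use a unitary eigenbasis in this order, and put $C_{ijl}=(\nabla_iR)_{j\bar l}$. For $\tau>0$ let $G_\tau=(R^2+\tau^2)^{1/2}$, viewed as a Hermitian metric with eigenvalues $G_{\tau,j}$, and set
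\[
\Phi(\tau)=|\nabla^{1,0}R|^2_{G_\tau}=\sum_{i,j,l}\frac{|C_{ijl}|^2}{G_{\tau,i}G_{\tau,j}G_{\tau,l}} .
\]
For $v>0$ put
\[
u=\mu_p+v,\qquad w=\prod_{j\le p}(\mu_j+v),\qquad\beta=1+uw\,\Phi(u),\qquad\kappa=\frac{uw}\beta .
\]
We determine $v=v(x)$ by $m\kappa=u/v$, that is,
\[
m=\Xi(v):=\frac uv\,\Phi(u)+\frac1{vw}.
\]
Every term of $\Xi$ is nonincreasing in $v$, and $\Xi$ decreases strictly from $\infty$ to $0$. So $v$ is well defined, and $v\le1$ for large $m$. Put $k=m\kappa=u/v\ge1$.

The terms of $\Phi(u)$ with an index $\le d-2$ are $\lesssim u^{-2}(\mu_{d-2}+v)^{-1}\lesssim1/(uw)$. If $C'$ denotes the components with all indices in $\{p,d\}$, it follows that
\begin{equation}\label{beta}
\beta\lesssim1+wu^{-2}|C'|^2 .
\end{equation}
For $j\in\{p,d\}$ we have $u\,\partial_u\log G_{u,j}\ge\frac12$. So the terms of $\Xi$ coming from $C'$, like $1/(vw)$, satisfy $-v\partial_v\log(\cdot)\ge1$. The other terms are $\lesssim1/(vw)$. Hence
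\begin{equation}\label{mono1}
-v\,\partial_v\Xi\gtrsim\Xi .
\end{equation}

Next let $t$ be the least number such that
\[
t\ge t_0:=\mu_d+v+u\beta^{-1/2}\qquad\text{and}\qquad\kappa\Phi(t)\le12 .
\]
Since $\kappa\Phi(u)\le1$ and $w\lesssim u$, we have
\begin{equation}\label{tk}
t\le2u,\qquad\kappa\lesssim u^2/\beta\le t^2 .
\end{equation}
Let $\Phi_d$ be the sum of the terms of $\Phi$ containing the index $d$. For $j\le p$ we have $G_{u,j}^2\le3G_{t,j}^2$, so the remaining terms of $\kappa\Phi(t)$ add up to less than $6$. Since $t\ge\mu_d$, we get
\begin{equation}\label{mono2}
\kappa\Phi(t)=12\quad\Longrightarrow\quad\kappa\Phi_d(t)\ge6\quad\text{and}\quad-\kappa t\,\Phi'(t)\ge3 .
\end{equation}
The functions $v$ and $t$ are locally Lipschitz by the implicit function theorem. Define $\hat g=G_t/\kappa$. By \eqref{tk}, $\hat g\gtrsim\omega$.

\emph{Step 2: bounded geometry.} Let $\xi$ be a $\hat g$-unit vector at a point where all these functions are differentiable. Then $|\xi|_\omega^2\le\kappa/t$, and
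\begin{equation}\label{derR}
|\nabla_\xi R|_{G_t}\lesssim(\kappa\Phi(t))^{1/2}\lesssim1,\qquad
\kappa^{1/2}|\nabla_\xi\nabla R|_{G_t}\lesssim\kappa/t^2\lesssim1 .
\end{equation}
First order perturbation theory gives $|\xi\mu_j|\lesssim\mu_j+t$. Freeze $\tau$ at the value of $t$ or of $u$. The entries of $\nabla_\xi G_\tau$ are those of $\nabla_\xi R$ multiplied by divided differences of the $1$-Lipschitz function $y\mapsto(y^2+\tau^2)^{1/2}$. Hence $|\nabla_\xi G_\tau|_{G_\tau}\lesssim1$, and \eqref{derR} gives $\kappa|\xi\Phi(\tau)|\lesssim1$.

Also $|\tau\Phi'(\tau)|\le3\Phi(\tau)$. It follows that $|\xi\,\Xi|\lesssim\Xi$ when $v$ is frozen. By \eqref{mono1}, $\xi\log v=O(1)$, and then the same holds for $u,w,\kappa,\beta,k$. Consequently $|\xi t_0|\lesssim t$, and \eqref{mono2} gives $\xi\log t=O(1)$. Therefore $|\nabla\hat g|_{\hat g}\lesssim1$.

At a point $x$, change the holomorphic coordinates of the slice affinely so that $\hat g(x)$ becomes Euclidean. Let $t,\kappa$ denote the values at $x$. In the new coordinates the derivatives of order $l\ge0$ of the Christoffel symbols of $\nabla$ are $O(\kappa^{1/2}t^{-1}(\kappa/t)^{l/2})$, which is $O(1)$ by \eqref{tk}. By Gronwall's inequality, $\hat g$ and $k$ are comparable to their central values on a ball of fixed radius. The form $R/\kappa$ and its first derivatives are $O(1)$ at $x$ by \eqref{derR}. Its derivatives of order $l\ge2$ are $O(t^{-1}(\kappa/t)^{l/2})=O(1)$ on the ball.

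The transition maps between these charts are holomorphic with bounded differential. After shrinking the balls, Cauchy's estimates bound all their derivatives. Smoothing $\hat g$ and $k$ now gives $g_0$ and $K_0$ satisfying (a). If $k\ge2$, then $\mu_p\ge u/2\ge t/4$. This gives (b), by the min-max principle.

\emph{Step 3: a pointwise bound for the volume.} Since $\det G_t\approx wt$,
\[
K_0^{d-1}dV_{g_0}\approx m^{d-1}\,\frac{\beta t}u\,dV_\omega .
\]
It suffices to bound the integral of $\beta t/u$ over $\{\beta>B\}$, with $B$ large and fixed. We work on this set.

Let $\Pi=\mu_1\cdots\mu_{d-2}$, with $\Pi=1$ if $d=2$. If $d\ge3$, then \eqref{beta} gives $\beta\lesssim(\mu_{d-2}+v)/u$, so $u\le\mu_{d-2}$. In all cases $w\approx\Pi u$.

Let $W$ be the adjugate of $R$. It is smooth and independent of $m$, and $|W|\approx\Pi\mu_p\lesssim w$. Let $a,b$ be as in Lemma~\ref{integrable}. Differentiating the adjugate at a diagonal matrix gives $|\nabla W|\lesssim\Pi$ and
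\begin{equation}\label{adj}
\begin{aligned}
\nabla_iW_{p\bar d}&=\pm\Pi C_{ipd},&\nabla_iW_{d\bar d}&=\pm\Pi C_{ipp}+O(|W|^{1/2}),\\
\nabla_iW_{d\bar p}&=\pm\Pi C_{idp},&\nabla_iW_{p\bar p}&=\pm\Pi C_{idd}+O(|W|^{1/2}).
\end{aligned}
\end{equation}
Indeed, the errors vanish for $d=2$, and otherwise are $\lesssim\Pi\mu_p/\mu_{d-2}\lesssim(\Pi\mu_p)^{1/2}$. Thus $\Pi|C'|\lesssim a$, and
\begin{equation}\label{beta2}
\beta\lesssim\frac{(\Pi|C'|)^2}w\lesssim\frac{a^2}w,\qquad\text{hence}\qquad |W|\lesssim\frac{a^2}B,\quad a\approx|\nabla W|\lesssim\Pi .
\end{equation}
We claim that
\begin{equation}\label{claim}
\frac{\beta t}u\lesssim\frac\beta k+1_{\{W\ne0\}}\frac{a^{4/3}b^{2/3}}{|W|}.
\end{equation}

This is clear if $k\le2$. Let $k>2$, so that $u\approx\mu_p$ and $w\approx|W|$. Each $\nabla_iW$ is within $O(b)$ of a multiple of the diagonal matrix $W$, and $|W_{p\bar p}/W_{d\bar d}|=\mu_d/\mu_p$. So \eqref{adj} gives
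\begin{equation}\label{prop}
\Pi|C_{ipd}|+\Pi|C_{idp}|\lesssim b,\qquad\Pi|C_{idd}|=\frac{\mu_d}{\mu_p}\,\Pi|C_{ipp}|+O(b).
\end{equation}
Since $R$ is closed, $C_{ijl}-C_{jil}=O(\mu_l)$, the error coming from the torsion of $\nabla$. As $\Pi\mu_p\lesssim b$, the first part of \eqref{prop} also bounds $\Pi|C_{dpp}|$ and $\Pi|C_{pdd}|$ by $O(b)$. The second part, with $i=d$ and with $i=p$, then bounds $\Pi|C_{ddd}|$ and $(\mu_d/\mu_p)\Pi|C_{ppp}|$ by $O(b)$. With \eqref{beta2} we obtain
\[
uw\,\Phi_d(u)\lesssim\frac{b^2}{|W|},\qquad\frac{\beta\mu_d}u\lesssim\frac{ab}{|W|},\qquad\beta^{1/2}\lesssim\frac{ab}{|W|}.
\]
If $t=t_0$, the last two bounds and $b\le a$ give \eqref{claim}. If $t>t_0$, then by \eqref{mono2}
\[
6\le\kappa\Phi_d(t)\lesssim\Big(\frac ut\Big)^3\kappa\Phi_d(u)\lesssim\Big(\frac ut\Big)^3\frac{b^2}{\beta|W|}.
\]
So $\beta t/u\lesssim\beta^{2/3}(b^2/|W|)^{1/3}$, and \eqref{claim} follows from \eqref{beta2}.

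\emph{Step 4: integration.} The last term of \eqref{claim} is independent of $m$ and integrable by Lemma~\ref{integrable}. For the first term put $\varepsilon=(a^2\Pi/m)^{1/3}$. From $k=muw/\beta\ge1$, $u\approx w/\Pi$ and \eqref{beta2} we get
\[
\frac\beta k\le\min\Big(muw,\frac{\beta^2}{muw}\Big)\lesssim a^2\min\Big(\frac{w^2}{\varepsilon^3},\frac{\varepsilon^3}{w^4}\Big)\lesssim\frac{a^2\varepsilon}{(|W|+\varepsilon)^2}.
\]
Let $\beta(x)>B$, and consider the $\omega$-ball about $x$ of radius $c\,a(x)$, with $c$ small and fixed. The functions $|\nabla W|$ and $\Pi$ are Lipschitz. So by \eqref{beta2}, $a$, $\Pi$ and $\varepsilon$ are comparable to constants on this ball, and some real component of $W$ has a partial derivative of size $\gtrsim a(x)$ throughout. Now (V2) and (V1) give $\int_{\{\beta>B\}}\beta/k\,dV_\omega\lesssim1$. This proves (c).
\end{proof}

\subsection{The second scaling}

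We now separate the two signs of the $(q+1)$-th eigenvalue.

\begin{proposition}\label{second}
Let $h$ be $q$-minimal, $q<d$. For large $m$ there are a Hermitian metric $g$ of bounded geometry, a smooth function $K\ge1$ and fixed constants $c_1,C_1>0$ with the following properties, where $\nu_1\le\dots\le\nu_d$ are the $g$-eigenvalues of $mR/K$.
\begin{itemize}
\item[(a)] $d\log K$, $mR/K$ and all fixed smooth functions on the slices are $g$-bounded. So is the connection $\sigma^{-1}\circ\nabla\circ\sigma$, for some automorphism $\sigma$ of $T^{1,0}M$.
\item[(b)] The set $\{K>C_1\}$ is a disjoint union of open sets $M_+$ and $M_-$, with $\pm\nu_{q+1}\ge0$ on $M_\pm$. At each of its points at most one $\nu_j$ has modulus less than $2c_1$.
\item[(c)] $\displaystyle\int_MK^{d-2}dV_g+\int_{\{|\nu_{q+1}|<c_1\}}K^{d-1}dV_g\lesssim m^{d-1}$.
\end{itemize}
\end{proposition}

\begin{proof}
Distances and norms refer to $g_0$ unless we say otherwise.

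\emph{Step 1: the parameters.} Let $\lambda$ now be the $(q+1)$-th $g_0$-eigenvalue of $mR/K_0$, and let $\Omega=\{K_0>C_0,\ |\lambda|<c_0\}$. On $\Omega$ this eigenvalue is uniformly separated from the others. So $\lambda$, its eigenplane $S$ and $N=S^\perp$ are $g_0$-bounded there. Take $F$ from Lemma~\ref{EL}, and let $\Sigma$ be its boundary in $\Omega$. Then $\lambda=0$ on $\Sigma$, and $\Sigma$ is invariant under flows tangent to $S$. Hence
\begin{equation}\label{vanish}
\text{all iterated derivatives of $\lambda$ along sections of $S$ vanish on }\Sigma .
\end{equation}

Put
\[s=\min\big(1,\dist(\cdot,\Sigma)\big)+K_0^{-1/2}.\]
Then $|\lambda|\lesssim s$ and $K_0\ge s^{-2}$. So we can fix $r_0>0$, and then $s_0\ll r_0$, such that the $2r_0$-neighbourhood of $O=\{s<s_0\}$ lies in $\Omega$. Define
\[
a(x)=s(x)+\sup\big\{|d\eta(x)|:\ \|\eta\|_{C^2(B(x,r_0))}\le1,\ \eta=0\text{ on }\Sigma\big\},
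\]
the ball being taken in a slice. (This function is unrelated to the $a$ of the previous proof.) Multiplication by cutoff functions shows that another fixed radius gives a comparable function. Together with Taylor's formula and the invariance of $\Sigma$, this gives the following facts near $O$.
\begin{itemize}
\item[(i)] If $\eta$ is $g_0$-bounded and vanishes on $\Sigma$, then $|d\eta|\lesssim a$ and $|\eta|\lesssim as$.
\item[(ii)] $a(y)\lesssim a(x)+\dist(x,y)$, and likewise for $s$.
\item[(iii)] The flow of a $g_0$-bounded section of $S$, for a short fixed time, changes $a$ and $s$ by bounded factors.
\end{itemize}
On $O$ define $\ell$ by
\begin{equation}\label{ell}
\ell^{-2}=\Big(\frac as\Big)^{2/3}+\frac{|\lambda|}{s^2}+\frac{|d\lambda|}s .
\end{equation}
Then $\ell\le1$ and $\ell^3a/s\le1$. By (i), $\ell^{-2}\lesssim a/s$, so $s\lesssim\ell^2$.

\emph{Step 2: bounded geometry.} Fix $x\in O$, and for the moment let $s,a,\ell$ be the values at $x$. Choose $g_0$-bounded orthonormal frames $U_1,U_2$ of $S$ and $V_1,\dots,V_{2d-2}$ of $N$ in which $J$ has constant matrix. Put
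\[
\tilde U_i=\ell U_i,\qquad\tilde V_j=sV_j,\qquad\tilde\lambda=\ell^2s^{-2}\lambda .
\]
Let $\Psi$ be the exponential map of the frame $(\tilde U,\tilde V)$ at $x$. It is a linear rescaling of that of $(U,V)$, so it is injective on a fixed ball. By Gronwall's inequality, $\Psi(y)$ lies within $O(s|y|)$ of $\exp(y_1\tilde U_1+y_2\tilde U_2)x$. By (ii) and (iii), the functions $s$ and $a$ are therefore comparable to their central values on the image of a small fixed ball.

On this image, every word in $\tilde U,\tilde V$ applied to $\tilde\lambda$ is $O(1)$. There are four cases.
\begin{itemize}
\item A word with at least two letters $\tilde V$ gives $O(\ell^2)$.
\item A nonempty word without $\tilde V$ gives $O(\ell^3s^{-2}\cdot as)=O(1)$, by \eqref{vanish} and (i).
\item Suppose there is exactly one $\tilde V$ and at least one $\tilde U$. Commuting $V$ to the left writes the unscaled expression as a sum of $g_0$-bounded vector fields applied to functions as in \eqref{vanish}. By (i) the result is $O(\ell^3s^{-1}a)=O(1)$.
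\item The functions $\tilde V_j\tilde\lambda$ and $\tilde\lambda$ are $O(1)$ at $x$ by \eqref{ell}. They are then $O(1)$ everywhere, by integration along rays.
\end{itemize}

The planes $S$ and $N$ are $R$-orthogonal, so $dR=0$ gives
\[
R([U_1,U_2],V_j)=V_j\big(R(U_1,U_2)\big)+R([U_1,V_j],U_2)-R([U_2,V_j],U_1).
\]
As $mR/K_0$ is uniformly nondegenerate on $N$, the $N$-component of $[U_1,U_2]$ is a combination of $\lambda$ and the $V_j\lambda$ with $g_0$-bounded coefficients. So the $\tilde V$-components of $[\tilde U_1,\tilde U_2]$ are such combinations of $s\tilde\lambda$ and the $\tilde V_j\tilde\lambda$. Every other structure function of the scaled frame is a $g_0$-bounded function times $\ell$, $s$ or $s^2/\ell$. Hence Lemma~\ref{frame} applies.

In the resulting chart, $mR/(K_0s^2)$ has bounded derivatives: its $N$-block is $g_0$-bounded, and its $S$-block is $\tilde\lambda$. Moreover $\ell(x)^2/\ell(\cdot)^2$ is comparable to
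\[
\ell^2(a/s)^{2/3}+|\tilde\lambda|+\sum_j|\tilde V_j\tilde\lambda|+\frac s\ell\sum_i|\tilde U_i\tilde\lambda| .
\]
This function is uniformly Lipschitz in the chart and is $\approx1$ at $x$. So $\ell(\cdot)\approx\ell(x)$ on a smaller fixed ball.

For $x\notin O$ we use a $g_0$-chart of fixed radius much smaller than $s_0$. Let $\hat s,\hat\ell$ equal $s,\ell$ on $O$ and $1$ elsewhere. Both are comparable to constants on every chart, since $\ell\approx1$ wherever $s\approx1$. The frames of two overlapping charts are thus related by matrices with bounded derivatives along the frames. Hence the transition maps are bounded in every $C^l$.

Smooth $\hat s,\hat\ell$ to functions $s',\ell'$. They equal $1$ outside a compact subset of $\Omega$. Let $\sigma$ be multiplication by $1/s'$ on $N$ and by $1/\ell'$ on $S$, and the identity outside $\Omega$. Put
\[g=g_0(\sigma\,\cdot,\sigma\,\cdot),\qquad K=C_*K_0s'^2\approx K_0s^2,\]
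with $C_*$ fixed so that $K\ge1$. Then $g$ has bounded geometry. The matrix of $\sigma^{-1}\circ\nabla\circ\sigma$ in the frame $(\ell'U,s'V)$ is the matrix of $\nabla$ in the frame $(U,V)$. Its entries are $g_0$-bounded $1$-forms, hence $g$-bounded. This proves (a).

For large $C_1$, the set $\{K>C_1\}$ lies in $\{K_0>C_0\}\setminus\Sigma$. Let $M_+$ be its intersection with $\{\lambda>0\}\cup\operatorname{int}F$, and $M_-$ its intersection with $\{\lambda<0\}\cup(\Omega\setminus F)$. The eigenvalues on $N$ have only been divided by $C_*$. So (b) holds for small $c_1$.

\emph{Step 3: the volume.} Outside $O$ we have $g\approx g_0$ and $K\approx K_0$, and Proposition~\ref{first}(c) suffices. Write $d\mathfrak m=K_0^{d-1}dV_{g_0}$. On $O$,
\[
K^{d-1}dV_g\approx\ell^{-2}d\mathfrak m,\qquad
K^{d-2}dV_g\lesssim\frac a{K_0s^3}\,d\mathfrak m\le\frac{aK_0^{-1/2}}{s^2}\,d\mathfrak m .
\]

Let $x\in O$ with $K(x)>C_1$. For large $C_1$ the ball $B(x,s/2)$ misses $\Sigma$, so $\lambda$ does not change sign on it. Taylor's formula then gives $|d\lambda|\lesssim|\lambda|/s+s$ at $x$, and \eqref{ell} becomes
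\[1\lesssim\ell^2(a/s)^{2/3}+\ell^2s^{-2}|\lambda| .\]
If also $|\nu_{q+1}(x)|<c_1$, then $\nu_{q+1}$ is the eigenvalue on $S$, and the last term is $O(c_1)$. For small $c_1$ we conclude that $\ell^{-2}\lesssim(a/s)^{2/3}$. On $\{K\le C_1\}$ the second integrand in (c) is bounded by a multiple of the first. It therefore remains to show that
\[
\int_Of\,d\mathfrak m\lesssim\mathfrak m(M),\qquad f=\Big(\frac as\Big)^{2/3}+\frac{aK_0^{-1/2}}{s^2}.
\]

If $f(x)$ is large, then so is $a(x)/s(x)$. There is then a function $\eta$ as in the definition of $a(x)$ with $|d\eta(x)|\ge a(x)/2$. On a ball of radius $c\,a(x)$, with $c$ small and fixed, $a$ and $K_0$ are comparable to constants, and some partial derivative of $\eta$ has size $\gtrsim a$. By Taylor's formula, $as\gtrsim|\eta|+\varepsilon$ on this ball, where $\varepsilon=a(x)K_0(x)^{-1/2}$. Thus
\[
f\lesssim\Big(\frac{a^2}{|\eta|}\Big)^{2/3}+\frac{a^2\varepsilon}{(|\eta|+\varepsilon)^2}
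\]
there. Now (V2), (V1) and Proposition~\ref{first}(c) finish the proof.
\end{proof}

\subsection{Proofs of Theorem~\ref{tech} and the Morse inequalities}

From now on $g$ is the metric of Proposition~\ref{second}, and balls refer to $g$. On forms with values in $L^m\otimes E$, the symbol $\nabla$ denotes the connection induced by the Chern connections of $g$, $L^m$ and $E$.

\begin{lemma}\label{local}
There is a fixed $r>0$ such that for every $\Lambda$ there is a constant $C_\Lambda$ with the following property. Suppose that $B(x,2r)\subset M_+$ and $j>q$, or that $B(x,2r)\subset M_-$ and $j\le q$. Let $\mathcal N$ be the number of Dirichlet eigenvalues $\le\Lambda$ of $D^2$ in degree $j$ on the ball $B(x,r)$ of a slice.
\begin{itemize}
\item[(a)] If $|\nu_{q+1}(x)|\ge c_1/2$ and $K(x)\ge C_\Lambda$, then $\mathcal N=0$.
\item[(b)] If $|\nu_{q+1}(x)|<c_1/2$, then $\mathcal N\le C_\Lambda K(x)^{d-1}$.
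\end{itemize}
\end{lemma}

\begin{proof}
Let $Z_1,\dots,Z_d$ be a $g$-bounded unitary frame. Let $R^\#$ be the derivation induced by $R$ on $(0,j)$-forms; its least eigenvalue is the sum of the $j$ least eigenvalues of $R$. Modulo first order operators in $\nabla$ with $g$-bounded coefficients,
\[
D^2\equiv\sum_i\nabla_{\bar Z_i}^*\nabla_{\bar Z_i}+mR^\#,\qquad
\nabla_{\bar Z_i}^*\nabla_{\bar Z_i}\equiv\nabla_{Z_i}^*\nabla_{Z_i}-mR(Z_i,\bar Z_i).
\]
In the quadratic form, integration by parts lets us express a first order term in $\nabla_{Z_i}$ through $\nabla_{\bar Z_i}$, and conversely. Such terms can therefore be absorbed. For constants $\epsilon_i\in[0,1]$ and compactly supported $f$ we get
\begin{equation}\label{bochner}
\begin{split}
\|Df\|^2+C\|f\|^2\ge{}&\frac12\sum_i\Big(\epsilon_i\|\nabla_{Z_i}f\|^2+(1-\epsilon_i)\|\nabla_{\bar Z_i}f\|^2\Big)\\
&+m\Big(\Big(R^\#-\sum_i\epsilon_iR(Z_i,\bar Z_i)\Big)f\,\Big|\,f\Big).
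\end{split}
\end{equation}

Take $\epsilon_i=1$ for $i\le q$, $\epsilon_{q+1}=\frac12$, and $\epsilon_i=0$ otherwise. Call the frame adapted at a point if $Z_1,\dots,Z_q$ span eigenvectors for $\nu_1,\dots,\nu_q$ and $Z_{q+1}$ is an eigenvector for $\nu_{q+1}$. At such a point the potential in \eqref{bochner} is at least
\[
K\Big(\sum_{i\le j}\nu_i-\sum_{i\le q}\nu_i-\tfrac12\nu_{q+1}\Big)\ge\tfrac12K|\nu_{q+1}|,
\]
under either hypothesis on the ball and on $j$. In case (a), choose a frame adapted at $x$. On the ball the potential is at least $K(c_1/4-O(r))$, and (a) follows for small $r$.

In case (b), $\nu_{q+1}$ is uniformly separated from the other eigenvalues on $B(x,2r)$. So we can choose a $g$-bounded frame adapted at every point, and the potential is nonnegative. Write $K=K(x)$, and let $\mathcal V$ be the span of the eigenforms in question, extended by zero. Using \eqref{bochner} with the above weights, and again with all $\epsilon_i=\frac12$, we obtain
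\begin{equation}\label{control}
\|\nabla_{Z_{q+1}}f\|+\|\nabla_{\bar Z_{q+1}}f\|+K^{-1/2}\|\nabla f\|\le C'_\Lambda\|f\|,\qquad f\in\mathcal V .
\end{equation}

Choose linear coordinates $(y',y'')\in\mathbb R^2\times\mathbb R^{2d-2}$ in the chart so that the real plane of $Z_{q+1}$ is spanned by $g$-bounded fields $U_i=\partial/\partial y'_i+(\text{terms in }\partial/\partial y'')$, $i=1,2$. Let $\mathcal T_i^\tau$ be pull-back by the flow of $U_i$, combined with parallel transport. For small $\delta$ put
\[
\mathcal Af=\delta^{-2}\int_0^\delta\!\!\int_0^\delta\mathcal T_1^{\tau_1}\mathcal T_2^{\tau_2}f\,d\tau_1d\tau_2 .
\]
Then $\|f-\mathcal Af\|\lesssim\delta\sum_i\|\nabla_{U_i}f\|$. The flows translate $y'$. So by the Cauchy--Schwarz inequality, for each $y'$ the map $f\mapsto(\mathcal Af)(y',\cdot)\in L^2(dy'')$ has norm $O(\delta^{-1})$.

Divide each fibre $y'=\mathrm{const}$ into cubes of side $\delta K^{-1/2}$. On each cube use a radial gauge, in which the connection form is $O(K^{1/2})$. Let $\mathcal Q$ be the fibrewise projection onto the sections that are constant on each cube. Its rank on a fibre is $O(\delta^{2-2d}K^{d-1})$, and the Poincar\'e inequality gives $\|f-\mathcal Qf\|\lesssim\delta(K^{-1/2}\|\nabla f\|+\|f\|)$. (For $d=1$, $\mathcal Q$ is the identity.)

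By \eqref{control}, for $\delta$ small in terms of $\Lambda$ we have $\|\mathcal{QA}f\|\ge\frac12\|f\|$ on $\mathcal V$. Computing the Hilbert--Schmidt norm fibre by fibre, we conclude that
\[\dim\mathcal V\le4\|\mathcal{QA}\|_{HS}^2\lesssim\delta^{-2d}K^{d-1}.\qedhere\]
\end{proof}

Choose $g$-bounded functions $\chi_\pm$ with $\chi_+^2+\chi_-^2=1$, such that $\chi_+$ is supported in $M_+\cap\{K\ge2C_1\}$ and equals $1$ on $M_+\cap\{K\ge3C_1\}$. Put
\[Y=\{K\le6C_1\}.\]
The forms $d\chi_\pm$ are supported in $Y$. By Proposition~\ref{second}(c), $Y$ is covered by $O(m^{d-1})$ charts. In each of them the curvature of $L^m\otimes E$ is $g$-bounded, so in a radial gauge $D$ is uniformly elliptic with coefficients bounded in every $C^l$. We use two standard consequences.

\begin{itemize}
\item[(H1)] If $\varpi$ is a fixed Borel function with $|\varpi(y)|\lesssim(1+y^2)^{-2d}$, then the kernel of $\varpi(D)$ is $O(1)$ on the diagonal over $Y$. This follows from interior elliptic estimates.
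\item[(H2)] For a differential operator $A$ on $M$, the supertrace $\Str(Ae^{-\tau D^2})$ has an asymptotic expansion in powers of $\tau^{1/2}$ as $\tau\to0$. Its coefficients are integrals of local expressions over $M$ and over the fixed point sets of the isotropy groups. If $A$ has bounded coefficients and is supported over one of the charts above, the coefficients and the remainder estimates on $0<\tau\le1$ are uniform.
\end{itemize}
For the expansion see \cite[Chapters 2 and 6]{BGV} and \cite[Chapter 14]{Du}. The uniformity is seen as follows. Finite propagation speed and elliptic estimates reduce the heat kernel, up to a uniform $O(\tau^\infty)$, to the sum over the isotropy group of the local parametrix, as in \cite[\S5.4]{MM}. An element $\gamma$ matters only near points that it moves by less than a small fixed amount. The centre of mass of the orbit under $\gamma$ is then a nearby fixed point. In normal coordinates there, $\gamma$ is linear, and its eigenvalues are roots of unity of bounded order. So the Gaussian integrals that occur are uniformly nondegenerate.

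\begin{lemma}\label{wrong}
We have $\Tr(\chi_+^2P_j)=O(m^{d-1})$ for $j>q$, and $\Tr(\chi_-^2P_j)=O(m^{d-1})$ for $j\le q$.
\end{lemma}

\begin{proof}
Let $\chi=\chi_+$ if $j>q$, and $\chi=\chi_-$ otherwise. Take the balls $B_\alpha$ and functions $\rho_\alpha$ of Section~\ref{scaled}, with the radius $r$ of Lemma~\ref{local}. For every form $f$,
\[
\sum_\alpha\|D(\rho_\alpha f)\|^2=\|Df\|^2+\sum_\alpha\|[D,\rho_\alpha]f\|^2\le\|Df\|^2+C_2\|f\|^2 .
\]
Put $\Lambda=C_2+2$, and let $Q_\alpha$ be the Dirichlet spectral projection on $B_\alpha$ for $[0,\Lambda]$ in degree $j$. Then, for $f$ of degree $j$,
\begin{equation}\label{IMS}
2\|f\|^2\le\|Df\|^2+\Lambda\sum_\alpha\|Q_\alpha\rho_\alpha f\|^2 .
\end{equation}

Consider the balls that meet $\operatorname{supp}\chi$. Those on which $K$ is below a large fixed constant have $\rk Q_\alpha=O(1)$, and their number is $O(m^{d-1})$ by the first integral in Proposition~\ref{second}(c). Lemma~\ref{local} applies to all the others. Using the second integral as well, we find that the ranks of these $Q_\alpha$ add up to $O(m^{d-1})$.

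Let $(f_i)$ be an orthonormal basis of eigenforms for the range of $P_j$. Then
\[
\|D(\chi f_i)\|^2=\operatorname{Re}(D^2f_i\,|\,\chi^2f_i)+\|[D,\chi]f_i\|^2\le\|\chi f_i\|^2+\|[D,\chi]f_i\|^2 .
\]
Apply \eqref{IMS} to $\chi f_i$ and sum over $i$. Since $f\mapsto\rho_\alpha\chi f$ is a contraction,
\[
\Tr(\chi^2P_j)\le\sum_i\|[D,\chi]f_i\|^2+\Lambda\sum_{B_\alpha\cap\operatorname{supp}\chi\ne\emptyset}\rk Q_\alpha .
\]
The first sum is $O(m^{d-1})$ by (H1).
\end{proof}

\begin{lemma}\label{index}
We have $\Str(\chi_+^2P)=(-1)^q\rk E\cdot\mathcal M_q\,m^d+O(m^{d-1})$.
\end{lemma}

\begin{proof}
Write $\phi=\chi_+^2$. For an odd, rapidly decreasing function $\varpi$, the supercommutator of $D$ and $\phi\,\varpi(D)$ has supertrace zero. That is,
\begin{equation}\label{trans}
\Str\big(\phi D\varpi(D)\big)=-\tfrac12\Str\big([D,\phi]\varpi(D)\big).
\end{equation}
Here $[D,\phi]$ is a $g$-bounded endomorphism supported in $Y$.

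Put $Z(\tau)=\Str(\phi e^{-\tau D^2})$. With $\varpi(y)=(1_{[-1,1]}(y)-e^{-y^2})/y$, formula \eqref{trans} and (H1) give $\Str(\phi P)=Z(1)+O(m^{d-1})$. With $\varpi(y)=ye^{-\tau y^2}$, formula \eqref{trans} and (H2) give, for $0<\tau\le1$,
\[
Z'(\tau)=\sum_{l=1}^{2d+2}b_l\,\tau^{-l/2}+O(m^{d-1}),\qquad b_l=O(m^{d-1}).
\]
Let $z(\phi,D)$ be the constant term in the expansion of $Z(\tau)$ as $\tau\to0$, for fixed $m$. Integrating from $\tau$ to $1$ and comparing constant terms, we obtain
\begin{equation}\label{const}
\Str(\phi P)=z(\phi,D)+O(m^{d-1}).
\end{equation}

Let $\sqrt2D^c$ be the spin$^c$ Dirac operator of $g$ twisted by $L^m\otimes E$. The difference $D^c-D$ is an odd self-adjoint endomorphism determined by the torsion of $g$ \cite[\S1.4]{MM}, so it is $g$-bounded. Take a $g$-bounded function $\zeta$ supported in $M_+\cap\{K\ge4C_1\}$ and equal to $1$ on $M_+\cap\{K\ge5C_1\}$. Put $D'=D+\zeta(D^c-D)$.

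The operators $D$ and $D'$ have the same index, so $z(1,D)=z(1,D')$. They agree near the support of $1-\phi$, so $z(1-\phi,D)=z(1-\phi,D')$. Finally $D'=D^c$ near $\operatorname{supp}\phi\setminus Y$, and (H2) holds for $D'$ and $D^c$ as well. Hence
\begin{equation}\label{spinc}
z(\phi,D)=z(\phi,D')=z(\phi,D^c)+O(m^{d-1}).
\end{equation}

The local equivariant index theorem \cite[Theorem 6.16]{BGV}, \cite[Chapters 11 and 14]{Du} states that
\[
z(\phi,D^c)=\sum_{(M',\gamma)}\frac1{n_{M'}}\int_{M'}\phi\;\mathrm{AS}_\gamma\wedge\operatorname{ch}_\gamma(L^m\otimes E).
\]
The sum runs over the fixed point components in Kawasaki's formula \cite{Ka}, with their multiplicities $n_{M'}$. One of them is $M$ itself, with multiplicity one, and the others have dimension at most $d-1$. The form $\mathrm{AS}_\gamma$ is a Chern--Weil form of the spin$^c$ connection, which is built from the Levi-Civita connection of $g$. Evaluated on a unitary connection of $T^{1,0}M$ instead, it is the equivariant Todd form $\mathrm{Td}_\gamma$.

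Join the Levi-Civita connection linearly to the Chern connection of $g$. Then join the latter to the connection in Proposition~\ref{second}(a), which is gauge equivalent to the Chern connection of $\omega$. All these connections are $g$-bounded. So transgression gives
\[\mathrm{AS}_\gamma=\mathrm{Td}_\gamma(\omega)+d\Upsilon_\gamma,\qquad|\Upsilon_\gamma|_g=O(1).\]
By Stokes' theorem, the exact term contributes the integral of $-d\phi\wedge\Upsilon_\gamma\wedge\operatorname{ch}_\gamma(L^m\otimes E)$. This form is supported in $Y$, where it is bounded. The fixed point sets are totally geodesic and have bounded volume in each chart. So the contribution is $O(m^{d-1})$.

The forms $\mathrm{Td}_\gamma(\omega)$ do not depend on $m$, and $0\le\phi\le1$. Therefore
\[
z(\phi,D^c)=\rk E\,\frac{m^d}{d!}\int_M\phi\,c_1(L,h)^d+O(m^{d-1}).
\]
Outside $Y$, Proposition~\ref{second}(b) shows that $\phi$ differs from $1_{\{\nu_{q+1}>0\}}$ only where $\nu_{q+1}=0$, and there $c_1(L,h)^d=0$. On $Y$ we have $m^d|c_1(L,h)^d|\lesssim dV_g$. The lemma now follows from \eqref{Mq}, \eqref{const} and \eqref{spinc}.
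\end{proof}

\begin{proof}[Proof of Theorem~\ref{tech}]
Since $\chi_+^2+\chi_-^2=1$,
\[
\sum_{j\le q}(-1)^j\Tr P_j=\Str(\chi_+^2P)+\sum_{j\le q}(-1)^j\Tr(\chi_-^2P_j)-\sum_{j>q}(-1)^j\Tr(\chi_+^2P_j).
\]
Apply Lemmas~\ref{wrong} and~\ref{index}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{weak} and~\ref{strong}]
It suffices to treat large $m$. For $q=d$, Kawasaki's Riemann--Roch theorem \cite{Ka} gives
\[\sum_j(-1)^jh^j_m=\rk E\,\frac{m^d}{d!}\int_Mc_1(L,h)^d+O(m^{d-1}),\]
which is the assertion of Theorem~\ref{strong}.

Let $q<d$. If $h$ is not $q$-minimal, choose $h'$ with $\mathcal M_q(h')<\mathcal M_q(h)$. Then \eqref{old} gives the strong inequality for large $m$, even with $C=0$.

If $h$ is $q$-minimal, use the metric of Theorem~\ref{tech}. By Hodge theory, the ranges of the $P_j$ form a finite-dimensional complex with cohomology $H^j_{b,m}(X,E)$. Hence
\[
\sum_{j=0}^q(-1)^{q-j}h^j_m\le\sum_{j=0}^q(-1)^{q-j}\Tr P_j=\rk E\cdot\mathcal M_q\,m^d+O(m^{d-1}).
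\]
This proves Theorem~\ref{strong}. Adding the inequalities of levels $q$ and $q-1$ gives Theorem~\ref{weak}.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma~\ref{integrable}}

Let $f=a^{4/3}b^{2/3}/|W|$ on $\{W\ne0\}$, and $f=0$ elsewhere. Note that $f\le a^2/|W|$. In a local orthonormal frame $\nabla W=dW+O(|W|)$, so we may compute $a$ and $b$ with ordinary derivatives. By (V1), it is enough to find, about each point $x$ where $f(x)$ is large, a ball on which $f$ has mean $O(1)$.

Put $a_0=a(x)$, and replace $W$ by $y\mapsto a_0^{-2}W(x+a_0y)$. This does not change the values of $f$. Now $|W(0)|$ is as small as we wish, $|dW(0)|\approx1$, and all higher derivatives are $O(1)$. We can therefore use a component of $W$ as the coordinate $y_1$ on a fixed box $\{|y_1|<c,\ |y'|<c\}$ which contains a fixed ball about the original point.

Let $W_0(y')=W(0,y')$. On the box $a\lesssim1$, and
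\[
|W|\approx|y_1|+|W_0|,\qquad W=W_0+y_1\partial_1W+O(y_1^2),\qquad|\partial_{y'}W|\lesssim|dW_0|+|y_1| .
\]
The middle relation gives $|W|\,|(\partial_1W)^\perp|=|W\wedge\partial_1W|\lesssim|W_0|+y_1^2$.

Put $\varrho=1+|dW_0|/|W_0|^{1/2}$ where $W_0\ne0$, and $\varrho=1$ elsewhere. Since $dW_0=0$ almost everywhere on $\{W_0=0\}$, for almost every $y'$ we get
\[
b\lesssim\frac{|W_0|}{|W|}+\varrho\,|W|^{1/2}.
\]
Hence
\[
\int_{-c}^cf\,dy_1\lesssim\int_{-c}^c\Big(\frac{|W_0|^{2/3}}{(|y_1|+|W_0|)^{5/3}}+\frac{\varrho^{2/3}}{|y_1|^{2/3}}\Big)dy_1\lesssim\varrho(y').
\]

It remains to see that $\int\varrho\,dy'=O(1)$. Suppose that $\varrho(y')>2$, and put $a_1=|dW_0(y')|>0$. On a ball about $y'$ whose radius is a small fixed multiple of $a_1$, we have $|dW_0|\approx a_1$, and some component $\eta$ of $W_0$ has a partial derivative of size $\gtrsim a_1$. There $\varrho\lesssim1+(a_1^2/|\eta|)^{1/2}$, so (V2) and (V1) apply.\qed

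\begin{thebibliography}{CSWZ}

\bibitem[BRT]{BRT} M. S. Baouendi, L. P. Rothschild and F. Treves, \emph{CR structures with group action and extendability of CR functions}, Invent. Math. 82 (1985).

\bibitem[BGV]{BGV} N. Berline, E. Getzler and M. Vergne, \emph{Heat kernels and Dirac operators}, Springer, 1992.

\bibitem[Be]{Be} B. Berndtsson, \emph{An eigenvalue estimate for the $\ddbar$-Laplacian}, J. Differential Geom. 60 (2002).

\bibitem[Bo]{Bo} J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier 19 (1969).

\bibitem[Bou]{Bou} T. Bouche, \emph{Sur les in\'egalit\'es de Morse holomorphes lorsque la courbure du fibr\'e en droites est d\'eg\'en\'er\'ee}, Ann. Scuola Norm. Sup. Pisa 18 (1991).

\bibitem[CSWZ]{CSWZ} H. Chen, G. Shao, W. Wang and X. Zhou, \emph{Cohomology growth for pseudoeffective line bundles on compact K\"ahler manifolds}, arXiv:2611.33601.

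\bibitem[D85]{D85} J.-P. Demailly, \emph{Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie}, Ann. Inst. Fourier 35 (1985), 189--229.

\bibitem[D10]{D10} J.-P. Demailly, \emph{Holomorphic Morse inequalities and asymptotic cohomology groups: a tribute to Bernhard Riemann}, Milan J. Math. 78 (2010).

\bibitem[Du]{Du} J. J. Duistermaat, \emph{The heat kernel Lefschetz fixed point formula for the spin-c Dirac operator}, Birkh\"auser, 1996.

\bibitem[FP]{FP} C. Fefferman and D. H. Phong, \emph{On positivity of pseudo-differential operators}, Proc. Nat. Acad. Sci. USA 75 (1978).

\bibitem[HR]{HR} P. Harrington and A. Raich, \emph{Closed range for $\ddbar$ and $\ddbar_b$ on bounded hypersurfaces in Stein manifolds}, Ann. Inst. Fourier 65 (2015).

\bibitem[HL]{HL} C.-Y. Hsiao and X. Li, \emph{Morse inequalities for Fourier components of Kohn-Rossi cohomology of CR manifolds with $S^1$-action}, Math. Z. 284 (2016); arXiv:1506.06459.

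\bibitem[HS]{HS} R.-T. Huang and G. Shao, \emph{Morse inequalities for Fourier components of Kohn-Rossi cohomology of CR covering manifolds with $S^1$-action}, arXiv:1809.06243.

\bibitem[Ka]{Ka} T. Kawasaki, \emph{The Riemann-Roch theorem for complex V-manifolds}, Osaka J. Math. 16 (1979).

\bibitem[MM]{MM} X. Ma and G. Marinescu, \emph{Holomorphic Morse inequalities and Bergman kernels}, Progr. Math. 254, Birkh\"auser, 2007.

\bibitem[MMZ]{MMZ} X. Ma, G. Marinescu and S. Zelditch, \emph{Scaling asymptotics of heat kernels of line bundles}, Contemp. Math. 644 (2015).

\bibitem[NSW]{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Balls and metrics defined by vector fields I: Basic properties}, Acta Math. 155 (1985).

\bibitem[Pu]{Pu} M. Puchol, \emph{Holomorphic Morse inequalities for orbifolds}, arXiv:1612.05183.

\bibitem[Q]{Q} X. Qin, \emph{Curvature rank, numerical dimension, and cohomology growth}, arXiv:2610.09295.

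\bibitem[WZ]{WZ} Z. Wang and X. Zhou, \emph{CR eigenvalue estimate and Kohn-Rossi cohomology}, arXiv:1905.03474.

\bibitem[YZ]{YZ} X. Yuan and T. Zhang, \emph{Effective bounds of linear series on algebraic varieties and arithmetic varieties}, J. Reine Angew. Math. 736 (2018).

\end{thebibliography}
\end{document}
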